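\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsthm,amsmath,amssymb,times}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\SU}{SU}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\cL}{c_{\mathrm{Lag}}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}

\begin{document}
\title{The Lagrangian capacity of coadjoint orbits and projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\renewcommand\thefootnote{}\footnotetext{\emph{Keywords:} Lagrangian tori, symplectic capacities, coadjoint orbits, rational curves}}

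\begin{abstract}
The Lagrangian capacity of a symplectic manifold is the supremum, over its Lagrangian tori, of the least positive area of a disc with boundary on the torus. Cieliebak and Mohnke introduced this invariant and computed it for complex projective space.

We compute it for every coadjoint orbit of every compact connected Lie group. The upper bound holds on any projective manifold with any K\"ahler form $\omega$: for each free rational curve $C$, every Lagrangian torus bounds a disc of positive area at most $\omega(C)/c_1(C)$. No monotonicity or semipositivity is assumed.
\end{abstract}

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$ and let $L\subset M$ be an embedded Lagrangian torus. Following \cite{CM}, put
\[
A_{\min}(L):=\inf\{\omega(\beta)\mid \beta\in\pi_2(M,L),\ \omega(\beta)>0\},\qquad
\cL(M,\omega):=\sup_L A_{\min}(L).
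\]
The second number is the \emph{Lagrangian capacity} of $M$. The areas of discs with boundary on $L$ form a subgroup of $\R$ which contains the areas of spheres. If $0<A_{\min}(L)<\infty$, then this subgroup is generated by $A_{\min}(L)$. We call $L$ \emph{integral} if the subgroup is contained in $\Z$.

Let $K$ be a compact connected Lie group with simple roots $\alpha_i$. Its coadjoint orbits are those of a simply connected semisimple group, so we take $K$ to be such a group. For a non-zero element $\xi$ of the closed positive Weyl chamber, let $\Orb_\xi$ be the orbit through $\xi$, and set
\[
\xi_i:=\langle\xi,\alpha_i^\vee\rangle,\qquad I:=\{i\mid \xi_i>0\},\qquad
\kappa:=\sum_{\alpha>0,\ \langle\xi,\alpha^\vee\rangle>0}\alpha,\qquad
\kappa_i:=\langle\kappa,\alpha_i^\vee\rangle .
\]
The orbit is a flag variety. Its Schubert curves $C_i$, $i\in I$, form a basis of $H_2(\Orb_\xi;\Z)$, and $c_1(C_i)=\kappa_i$. We normalize the Kostant--Kirillov--Souriau form $\omega_\xi$ so that $\omega_\xi(C_i)=\xi_i$.

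The problem of finding the Gromov width of $\Orb_\xi$ has been studied extensively \cite{KT,CC,FLP}. For the Lagrangian capacity, the basic result concerns projective space.

\begin{Thm}[\cite{CM}]\label{thm:CM}
If the lines in $\C\PP^n$ have area $1$, then $\cL(\C\PP^n)=1/(n+1)$.
\end{Thm}

The proof in \cite{CM} stretches the neck around $L$ and follows a line with a tangency constraint. The line breaks into a punctured sphere and at least $n+1$ discs. The argument uses transversality and the fact that lines have the least area among spheres. Tonkonog \cite{To} related a similar degeneration, for monotone tori, to descendant Gromov--Witten invariants. Further upper bounds for $A_{\min}$ have been obtained in Liouville domains \cite{FL} and in the toric setting \cite[Theorem 5]{Fa}.

\begin{Ex}
For $K=\SU(2)$ the orbit is a sphere of area $\xi_1$. An embedded circle divides it into two discs, so the capacity is $\xi_1/2$, and it is attained by the equator.

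For a regular orbit of $\SU(3)$ there are two areas $\xi_1,\xi_2$, and $\kappa_1=\kappa_2=2$. If $A_{\min}(L)>0$, then both areas are multiples of it. Hence the capacity vanishes when $\xi_1/\xi_2$ is irrational, and it is at most $1$ when $\xi_1,\xi_2$ are coprime integers. In the second case we will find that it equals $1$ if $\xi_1,\xi_2\geqslant2$, and $1/2$ otherwise.
\end{Ex}

On a general orbit each Schubert curve imposes its own constraint, whether or not it has least area, and the symplectic form need not be semipositive. Our main result shows that the same constraints hold on every projective manifold, and that on coadjoint orbits there are no others. Recall that a non-constant holomorphic map $v\colon\PP^1\to X$ is \emph{free} if $v^*TX$ is globally generated. Free maps exist exactly when the projective manifold $X$ is uniruled.

\begin{Thm}[Main Theorem]\label{thm:main}\leavevmode
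\begin{enumerate}
\item[(a)] Let $X$ be a smooth complex projective variety with a K\"ahler form $\omega$, and let $A\in H_2(X;\Z)$ be the class of a free rational curve. Then
\[
\cL(X,\omega)\leqslant \frac{\omega(A)}{c_1(A)}.
\]
\item[(b)] For every coadjoint orbit $\Orb_\xi$ as above,
\[
\cL(\Orb_\xi,\omega_\xi)=\max\{a>0\mid \xi_i/a\in\Z\text{ and }\xi_i/a\geqslant\kappa_i\text{ for all }i\in I\},
\]
where the maximum of the empty set is $0$.
\end{enumerate}
\end{Thm}

Thus if the $\xi_i$ are integers with greatest common divisor $1$, the capacity is $1/\lceil\max_{i\in I}\kappa_i/\xi_i\rceil$. If they are incommensurable, it is $0$. Part (a) also gives $\cL(X,\omega)\leqslant1$ for every Fano manifold with $[\omega]=c_1(X)$. So in every Fano manifold, any monotone Lagrangian torus attains the capacity.

The proof goes through the one-point descendant invariant $N_A$, which is defined for classes with $c_1(A)\geqslant2$ and is recalled in Section \ref{sec:background}. In Section \ref{sec:areas} we place the marked point on an integral torus and degenerate the complex structure near the torus to a tropical limit. The symplectic area of a holomorphic sphere then concentrates near finitely many points of its domain, each carrying an integer mass. It follows that the first few moments of the area measure cannot all vanish, and this forces $N_A=0$ whenever $c_1(A)>\omega(A)$ (Proposition \ref{prop:vanishing}). Section \ref{sec:free} shows that a free rational curve with $c_1>\omega$ produces such a class with $N_A>0$ (Proposition \ref{prop:positive}). Section \ref{sec:tori} constructs integral tori in coadjoint orbits (Proposition \ref{prop:tori}). These three statements combine as follows.

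\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) Let $L\subset X$ be a Lagrangian torus with $A_{\min}(L)>0$. Since $X$ contains a sphere of positive area, $A_{\min}(L)$ is finite. Rescale $\omega$ so that $A_{\min}(L)=1$. Then $L$ is integral and all spheres have integer area. We must show that $c_1(A)\leqslant\omega(A)$.

If this fails, Proposition \ref{prop:positive} gives a class $A'$ such that $\omega(A')$ is a positive integer, $c_1(A')>\omega(A')$, and $N_{A'}>0$. This contradicts Proposition \ref{prop:vanishing}.

(b) Let $L\subset\Orb_\xi$ be a Lagrangian torus with $a=A_{\min}(L)>0$. Each $\xi_i$, $i\in I$, is the area of a sphere, so $\xi_i/a\in\Z$. The tangent bundle of a flag variety is globally generated, so $C_i$ is free, and (a) gives $\xi_i/a\geqslant\kappa_i$.

Conversely, suppose that $a$ satisfies these conditions and put $\lambda=\xi/a$. By Proposition \ref{prop:tori}, $(\Orb_\lambda,\omega_\lambda)$ contains an integral Lagrangian torus. Scaling the form by $a$ gives a torus in $(\Orb_\xi,\omega_\xi)$ with $A_{\min}\geqslant a$.
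\end{proof}

Part (b) has an interpretation in geometric quantization. For an ample line bundle $\E$ on a flag variety $X$, it says that a K\"ahler form in the class $c_1(\E)$ admits an integral Lagrangian torus if and only if $K_X\otimes\E$ has a non-zero section. We do not claim such an equivalence for other projective manifolds.

Several ingredients are borrowed. The plan of degenerating around $L$ and counting discs is that of \cite{CM}. The sections in Section \ref{sec:areas} are analogues, for measures, of Kapranov's description of the cotangent line class on $\overline M_{0,m}$ \cite{Kap}. Section \ref{sec:free} uses Givental's contraction of a stable map to a tuple of polynomials \cite{Gi}, and its choice of a class of least area follows the proof by Koll\'ar and Ruan that uniruledness is a symplectic invariant \cite{Ko2,Ru}. The degeneration in Section \ref{sec:tori} is that of Kaveh \cite{Ka2}; see also \cite{HK,FLP}.

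\section{Background}\label{sec:background}

\subsection{Stable maps and descendant invariants}\label{ss:gw}

Fix a compatible almost complex structure $J$ on $M$ and a non-zero class $A\in H_2(M;\Z)$. Let $\M(A,J)$ be the space of stable $J$-holomorphic maps $u\colon C\to M$ of genus zero and class $A$ with one marked point $z_0$. With the Gromov topology it is compact and metrizable \cite[Chapter 5]{MS}. Write $\ev(u)=u(z_0)$ and $\M_x(A,J)=\ev^{-1}(x)$.

The cotangent lines $T^*_{z_0}C$ form an orbibundle $\LL$. If $\ell$ is divisible by the orders of all automorphism groups, then $\LL^{\ell}$ is an ordinary line bundle. Put $\psi=c_1(\LL^\ell)/\ell\in\check H^2(\M(A,J);\Q)$.

The virtual fundamental class is a linear functional on the rational \v Cech cohomology of $\M(A,J)$ in degree $2(n+c_1(A)-2)$. We use only the following two of its properties, which hold on every closed symplectic manifold \cite{Pa,HS}.
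\begin{enumerate}
\item[(V1)] If a class is defined on the parametrized moduli space of a path $J_t$, then it has the same integral over the virtual classes at the two ends.
\item[(V2)] If $\mathcal U\subset\M(A,J)$ is an open set of regular maps with smooth domain, then on classes compactly supported in $\mathcal U$ the virtual class is integration over the oriented orbifold $\mathcal U$. For integrable $J$ the orientation is the complex one.
\end{enumerate}
For $k=c_1(A)-2\geqslant0$, define
\[
N_A:=\int_{[\M(A,J)]^{\mathrm{vir}}}\psi^k\cup\ev^*[\mathrm{pt}].
\]
By (V1), this number does not depend on $J$.

\begin{Lem}\label{lem:local}
Let $t_1,\dots,t_k$ be continuous sections of $\LL^\ell$ over $\M_x(A,J)$, with common zero set $F$.
\begin{enumerate}
\item[(i)] If $F$ is empty, then $N_A=0$.
\item[(ii)] Suppose that $J$ is integrable, that $F$ is a non-empty finite set of free maps with smooth domain, and that the $t_j$ are holomorphic near $F$. Then $N_A>0$.
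\end{enumerate}
\end{Lem}

\begin{proof}
Extend the $t_j$ continuously to $\M(A,J)$. Each $t_j$ lifts $\ell\psi$ to a class supported on its zero set, and $\ev^*[\mathrm{pt}]$ lifts to a class supported on $\M_x(A,J)$. Hence $\ell^k\psi^k\cup\ev^*[\mathrm{pt}]$ lifts to a class supported on $F$. This proves (i).

At a free map $v$ we have $H^1(\PP^1,v^*TM(-1))=0$. So $v$ is regular, and $\ev$ is a holomorphic submersion in an orbifold chart around $v$. By (V2), $\ell^kN_A$ is the sum over $v\in F$ of the local degree of $(\ev,t_1,\dots,t_k)$ at $v$, divided by $|\mathrm{Aut}(v)|$. This local degree equals that of $(t_1,\dots,t_k)$ on the fibre $\ev^{-1}(x)$. It is positive, because a holomorphic map with an isolated zero has positive local degree.
\end{proof}

\subsection{The measure associated to a stable map}\label{ss:measure}

Let $u\colon C\to M$ belong to $\M_x(A,J)$. Call the irreducible component $C_0$ containing $z_0$ the \emph{main component}, and write $v=u|_{C_0}$. The rest of $C$ consists of trees of spheres attached at the nodes of $C_0$, which we call \emph{branches}. By stability, every branch has positive area, and if $v$ is constant then there are at least two branches.

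An \emph{affine coordinate} for $u$ is a biholomorphism $z\colon C_0\to\C\cup\{\infty\}$ with $z(z_0)=\infty$. It determines a basis vector $e_z=d(1/z)$ of $T^*_{z_0}C$, and
\begin{equation}\label{eq:frame}
e_{az+b}=a^{-1}e_z .
\end{equation}
Let $\sigma$ be a closed $2$-form on $M$ which vanishes near $x$. Collapsing each branch to its node pushes $u^*\sigma$ forward to the signed measure
\[
\mu_\sigma(u):=v^*\sigma+\sum_y\sigma(B_y)\,\delta_y ,
\]
where $B_y$ is the class of the branch at the node $y$. In an affine coordinate this is a compactly supported measure on $\C$ of total mass $\sigma(A)$.

\begin{Lem}\label{lem:cont}
Let $u^\nu\to u$ in $\M_x(A,J)$ and let $z$ be an affine coordinate for $u$. There are affine coordinates $z^\nu$ for $u^\nu$ such that $e_{z^\nu}\to e_z$ and, in these coordinates,
\[
\int z^j\,d\mu_\sigma(u^\nu)\longrightarrow\int z^j\,d\mu_\sigma(u)
\]
for every $j\geqslant0$ and every $\sigma$ as above.
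\end{Lem}

\begin{proof}
Let $Z\subset\C$ be the set of nodes on $C_0$. By the definition of Gromov convergence \cite[Chapter 5]{MS}, the main components can be parametrized so that $v^\nu\to v$ smoothly on compact subsets of $\PP^1\setminus Z$, the nodes of $u^\nu$ accumulate only at $Z$, and the marked points tend to $\infty$. Composing with M\"obius maps tending to the identity, we put the marked points at $\infty$. This defines $z^\nu$, and $e_{z^\nu}\to e_z$ by the definition of the topology on $\LL$.

The measures $\mu_\sigma(u^\nu)$ are supported in a fixed compact subset of $\C$, since $v^\nu\to v$ near $\infty$. They converge smoothly away from $Z$. Their total variations are bounded by a constant times $\omega(A)$.

Let $D$ be a small disc around $y\in Z$. Gromov convergence preserves the homotopy class of each bubble tree. So for large $\nu$ the part of $u^\nu$ over $D$ is homotopic to the part of $u$ over $D$, by a homotopy which is $C^1$-small on $\partial D$. As $\sigma$ is closed, $\mu_\sigma(u^\nu)(D)\to\mu_\sigma(u)(D)$. Letting $D$ shrink, we conclude that the measures converge weakly.
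\end{proof}

\subsection{Free curves and string polytopes}\label{ss:alg}

Let $X$ be a smooth complex projective variety. Write $\Mor_B(x)$ for the scheme of maps $v\colon\PP^1\to X$ of class $B$ with $v(\infty)=x$. We need the following facts from \cite[II.1 and II.3]{Ko}. The maps of bounded degree form a scheme of finite type. If $x$ is very general, then every non-constant map $\PP^1\to X$ through $x$ is free, so each $\Mor_B(x)$ is empty or smooth of dimension $c_1(B)$. If moreover $B$ is the class of a free curve, then $\Mor_B(x)$ is non-empty.

Now let $X=K^\C/P$ be the flag variety underlying $\Orb_\xi$. A dominant integral weight $\lambda$ with $\lambda_i=0$ for $i\notin I$ defines a line bundle $\E_\lambda$ of degree $\lambda_i$ on $C_i$. By the Borel--Weil--Bott theorem, $\chi(\E_\lambda)=h^0(\E_\lambda)>0$. The anticanonical bundle is $\E_\kappa$. If $\lambda_i>0$ for all $i\in I$, then $\E_\lambda$ is very ample and $\omega_\lambda$ is a K\"ahler form in the class $c_1(\E_\lambda)$.

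\begin{Thm}[\cite{Li,Ka1,FO}]\label{thm:string}
Suppose that $\E_\lambda$ is ample, and let $n=\dim_\C X$. There are a birational morphism $\Phi\colon\C^n\to X$, a section $\tau$ of $\E_\lambda$ with no zeros on the image of $\Phi$, and a rational polytope $\Delta\subset\R^n$ with the following property. For every $m\geqslant1$, the lexicographically highest exponents of the polynomials
\[
\Phi^*(f/\tau^m),\qquad 0\neq f\in H^0(X,\E_\lambda^m),
\]
are exactly the lattice points of $m\Delta$.
\end{Thm}

Explicitly, $\Phi(t)=\exp(t_1F_{i_1})\cdots\exp(t_nF_{i_n})P$, where the $F_i$ are the negative Chevalley generators and $(i_1,\dots,i_n)$ is a reduced word for the shortest element of the coset $w_0W_P$. The polytope $\Delta$ is the corresponding string polytope.

\section{Symplectic areas of spheres through an integral torus}\label{sec:areas}

In this section $(M,\omega)$ is any closed symplectic manifold, $L\subset M$ is an integral Lagrangian torus, and $x\in L$. We fix a class $A$ whose area $d=\omega(A)$ is a positive integer.

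\subsection{The concentration argument}

Let $0<\eta<1$. We say that a measure $\mu$ on $\C$ is \emph{$\eta$-concentrated} if it is a finite sum of positive measures $\mu_i$, carried by compact sets $D_i$, such that each $\mu_i$ has positive integer mass and
\[
\diam\Big(\bigcup_jD_j\Big)>0,\qquad \diam D_i\leqslant\eta\,\diam\Big(\bigcup_jD_j\Big)\quad\text{for all } i.
\]
The sets $D_i$ need not be disjoint. The condition is invariant under affine changes of coordinate. It is also preserved when we add point masses of positive integer weight.

Choose Weinstein coordinates $(p,q)\in\R^n\times\R^n/\Z^n$ on a neighborhood of $U=\{|p|\leqslant3\varepsilon\}$, so that $L=\{p=0\}$ and $\omega=\sum dp_j\wedge dq_j$. For $s>0$, the local complex coordinates
\[
\zeta_j=sp_j+\sqrt{-1}\,q_j
\]
define a compatible complex structure on $U$. Let $J_s$ be any compatible almost complex structure on $M$ which extends it.

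Let $\phi(p)=f(|p|)$, where $f$ is smooth, $f'$ is non-decreasing, $f'(r)=0$ for $r\leqslant\varepsilon$, and $f'(r)=r$ for $r\geqslant2\varepsilon$. Then $\phi$ is convex. Define
\[
\sigma:=\omega-d\beta,\qquad \beta:=\sum_j\Big(p_j-\frac{\partial\phi}{\partial p_j}\Big)dq_j ,
\]
where $\beta$ is extended by zero outside $U$. The form $\sigma$ vanishes on $\{|p|\leqslant\varepsilon\}$ and equals $\omega$ outside $\{|p|\leqslant2\varepsilon\}$. On $U$ it is $\sum\phi_{ij}\,dp_i\wedge dq_j$, where $\phi_{ij}$ is the Hessian of $\phi$. For a tangent vector $w=(a,b)$ we have $J_sw=(-b/s,sa)$, so
\[
\sigma(w,J_sw)=\sum_{i,j}\phi_{ij}\,(s\,a_ia_j+s^{-1}b_ib_j)\geqslant0 .
\]
Hence $\mu_\sigma(u)$ is a positive measure of mass $d$ for every $u\in\M_x(A,J_s)$.

\begin{Pro}\label{prop:conc}
Let $0<\eta<1$ and $s\geqslant48d/(\eta\varepsilon^2)$. Then $\mu_\sigma(u)$ is $\eta$-concentrated for every $u\in\M_x(A,J_s)$.
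\end{Pro}

\begin{proof}
Each branch of $u$ contributes a point mass of positive integer weight. If $v$ is constant, there are at least two branches, and we are done. So assume that $v$ is non-constant. It suffices to prove that $v^*\sigma$ is $\eta$-concentrated.

Over $U$, the map $h=p\circ v$ is the real part of the locally defined holomorphic map $\zeta\circ v/s$. Thus $h$ is harmonic, and $v^*\omega$ is $s|\nabla h|^2$ times the area form of the coordinate $z$. Choose a regular value $r\in(\varepsilon/2,\varepsilon)$ of $|h|$, and let $S$ be the component of $\{|h|<r\}$ which contains $\infty$. Then
\begin{equation}\label{eq:energy}
E:=\int_S|\nabla h|^2\leqslant\frac ds\leqslant\frac{\eta\varepsilon^2}{48}\leqslant\frac{\eta r^2}{12}.
\end{equation}
The complement of $S$ in the sphere is a finite union of disjoint closed topological discs $D_i\subset\C$. It is non-empty, since $\omega$ is exact on $U$ and $v$ has positive area. The form $v^*\sigma$ vanishes on $S$.

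We first check that $v^*\sigma$ has positive integer mass on each $D_i$. The loop $v(\partial D_i)$ lies in $\{|p|=r\}$. Retracting it radially onto $L$ extends $v|_{D_i}$ to a disc with boundary on $L$, and $\sigma$ vanishes on the added cylinder. Since $\beta$ vanishes on $L$, the $\sigma$-area of this disc equals its $\omega$-area, which is an integer.

Just inside $\partial D_i$ we have $|h|>r$, so the maximum principle shows that $v(D_i)$ is not contained in $U$. Outside $U$ we have $\sigma=\omega$, and $v$ is non-constant. The mass is therefore positive.

It remains to compare diameters. Choose the affine coordinate so that $D=\bigcup D_i$ contains $0$ and has diameter $1$. Then $h$ is harmonic on $\{|z|>1\}\cup\{\infty\}$ and $h(\infty)=0$. On this region we can write
\[
h=\operatorname{Re}\sum_{j\geqslant1}a_jz^{-j},\qquad a_j\in\C^n,\qquad \pi\sum_{j\geqslant1}j|a_j|^2\leqslant E .
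\]
By Cauchy--Schwarz and \eqref{eq:energy}, $|h|\leqslant\sqrt E\leqslant r/2$ on the circle $|z|=2$.

Fix $i$ and let $\delta=\diam D_i$. After a rotation, the projection of $D_i$ to the real axis is an interval of length $\delta$. Over each point of this interval, follow the vertical line downward from the upper half of the circle $|z|=2$ until it first meets $D$. This segment has length at most $3$ and lies in $\overline S$. Along it, $|h|$ goes from at most $r/2$ to $r$. The integral of $|\nabla h|^2$ over the segment is therefore at least $r^2/12$.

Integrating over the interval gives $E\geqslant\delta r^2/12$. By \eqref{eq:energy}, $\delta\leqslant\eta$.
\end{proof}

\subsection{Moments as sections of the cotangent line}

A divisor of degree $d$ on $\C$ is determined by its first $d$ power sums. We need a version of this fact for concentrated measures.

\begin{Lem}\label{lem:moments}
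There is $\eta\in(0,1)$, depending only on $d$, such that no $\eta$-concentrated measure $\mu$ of mass $d$ satisfies $\int z^j\,d\mu=0$ for all $j=1,\dots,d$.
\end{Lem}

\begin{proof}
Otherwise there is a sequence of such measures with $\eta\to0$. Dilate each of them so that $\bigcup D_i$ has diameter $1$. The barycenter $0$ lies in the convex hull of $\bigcup D_i$, so this set lies in the closed unit disc.

There are at most $d$ pieces. After passing to a subsequence, their number and their masses $d_i$ are constant, and each $D_i$ converges to a point $y_i$. The set of the $y_i$ has diameter $1$. On the other hand,
\[
\sum_id_i=d,\qquad \sum_id_iy_i^j=0\quad(1\leqslant j\leqslant d).
\]
Newton's identities give $\prod_i(z-y_i)^{d_i}=z^d$. So all the $y_i$ vanish, a contradiction.
\end{proof}

\begin{Pro}\label{prop:vanishing}
Suppose that $M$ contains an integral Lagrangian torus. If $\omega(A)$ is a positive integer and $c_1(A)>\omega(A)$, then $N_A=0$.
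\end{Pro}

\begin{proof}
Take $\eta$ from Lemma \ref{lem:moments} and $s$ from Proposition \ref{prop:conc}. For $u\in\M_x(A,J_s)$, choose an affine coordinate $z$ and put
\[
b=\frac1d\int z\,d\mu_\sigma(u),\qquad
m_j(u)=\Big(\int(z-b)^j\,d\mu_\sigma(u)\Big)\,e_z^{\otimes j}\qquad(2\leqslant j\leqslant d).
\]
By \eqref{eq:frame}, $m_j(u)$ does not depend on the choice of $z$. By Lemma \ref{lem:cont}, $m_j$ is a continuous section of $\LL^j$.

In the coordinate $z-b$, the first moment of $\mu_\sigma(u)$ vanishes. Proposition \ref{prop:conc} and Lemma \ref{lem:moments} therefore show that $m_2,\dots,m_d$ have no common zero. (For $d=1$ this says that $\M_x(A,J_s)$ is empty.)

For sufficiently divisible $\ell$, the powers $m_j^{\ell/j}$ are $d-1$ sections of $\LL^\ell$ without a common zero. We have $k=c_1(A)-2\geqslant d-1$. After adding $k-d+1$ copies of the zero section, Lemma \ref{lem:local}(i) applies.
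\end{proof}

\section{Descendant invariants of free curves}\label{sec:free}

Let $X$ be a smooth projective variety with complex structure $J$, and let $\omega$ be a K\"ahler form which takes integer values on spheres. Assume that some free rational curve has $c_1>\omega$. Among the classes of such curves, choose a class $A$ of least area. Put
\[
d=\omega(A),\qquad k=c_1(A)-2\geqslant d-1 .
\]
We will show that $N_A>0$. Reducible curves of class $A$ may be obstructed, so we look for sections of $\LL^\ell$ whose common zeros avoid them.

Fix a very general point $x$ and an embedding $X\subset\PP^N$ with homogeneous coordinates $Z_0,\dots,Z_N$ in which $x=[1:\dots:1]$. Let $e$ be the degree of $A$ in this embedding. Given $u\in\M_x(A,J)$ and an affine coordinate, write
\[
v=[Q_0:\dots:Q_N],
\]
where the $Q_i$ are monic polynomials of equal degree with no common zero. Put
\[
P_i(z):=Q_i(z)\prod_y(z-y)^{e_y},
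\]
where $e_y$ is the degree of the branch at the node $y$. Each $P_i$ is monic of degree $e$. The $P_i$ are not all equal to one polynomial $(z-y)^e$, since that would mean that $v$ is constant and has a single branch.

Let $\mathcal P$ be the variety of $(N+1)$-tuples of monic polynomials of degree $e$, with the tuples $((z-y)^e,\dots,(z-y)^e)$ removed. The two-dimensional group of affine coordinate changes acts on $\mathcal P$ with finite stabilizers.

Translate so that the roots of $P_0$ sum to zero. Then the non-leading coefficients of the $P_i$ are not all zero, and dilations act on the coefficients of $z^{e-j}$ with weight $j$. The quotient of $\mathcal P$ is thus a weighted projective space $\mathbb W$, and we obtain a map
\[
\Pi\colon\M_x(A,J)\to\mathbb W .
\]

\begin{Lem}\label{lem:sections}
For sufficiently divisible $\ell$, a weighted homogeneous polynomial $T$ of degree $\ell$ on $\mathbb W$ defines a continuous section of $\LL^\ell$ over $\M_x(A,J)$. This section vanishes exactly on $\Pi^{-1}(\{T=0\})$ and is holomorphic on the locus of smooth domains.
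\end{Lem}

\begin{proof}
The section is $T(P_0,\dots,P_N)\,e_z^{\otimes\ell}$, computed in a coordinate in which the roots of $P_0$ sum to zero. It is well defined by \eqref{eq:frame}. The coefficients of the $P_i$ are regular functions on $\Mor_A(x)$, so only continuity requires an argument.

Choose a Hermitian metric on the hyperplane bundle of $X$ for which $|Z_i|=1$ near $x$. Its Chern form $\sigma_i$ vanishes near $x$. By the Poincar\'e--Lelong formula, the difference between the zero divisor of $P_i$ and the measure $\mu_{\sigma_i}(u)$ is a constant multiple of the Laplacian of $\log|Z_i\circ v|$. This function has compact support in $\C$.

Since $z^j$ is harmonic, it follows that the $j$-th power sum of the roots of $P_i$ equals $\int z^j\,d\mu_{\sigma_i}(u)$. By Lemma \ref{lem:cont} and Newton's identities, the coefficients of $P_i$ converge along convergent sequences of stable maps, in the coordinates provided by that lemma. This proves continuity.
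\end{proof}

\begin{Lem}\label{lem:dim}
The image under $\Pi$ of the stable maps with reducible domain lies in a closed subvariety of $\mathbb W$ of dimension at most $d-2$.
\end{Lem}

\begin{proof}
Consider a stable map with $j\geqslant1$ branches whose main component has class $B$. Each branch has area at least $1$, so $\omega(B)\leqslant d-j$.

If $v$ is non-constant, then it is free because it passes through $x$. Since $\omega(B)<d$, the choice of $A$ gives $c_1(B)\leqslant\omega(B)$. Therefore
\[
\dim\Mor_B(x)=c_1(B)\leqslant d-j .
\]
The same bound holds when $v$ is constant, since $\Mor_0(x)$ is a point.

For fixed degrees of the branches, the tuple $(P_0,\dots,P_N)$ is a regular function of $v$ and of the positions of the $j$ nodes. So it lies in the image of $\Mor_B(x)\times\C^j$, which has dimension at most $d$. Only finitely many classes $B$ and lists of degrees occur.

The union of these images meets $\mathcal P$ in an invariant constructible set of dimension at most $d$. Its image in $\mathbb W$ has dimension at most $d-2$, and so does the closure of that image.
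\end{proof}

\begin{Pro}\label{prop:positive}
Let $X$ be a smooth projective variety with a K\"ahler form $\omega$ which takes integer values on spheres. Suppose that some free rational curve has $c_1>\omega$. If $A$ has least area among the classes of such curves, then $N_A>0$.
\end{Pro}

\begin{proof}
The stable maps with smooth domain in $\M_x(A,J)$ form the quotient of $\Mor_A(x)$ by affine coordinate changes. This locus is non-empty, has dimension $k$, and consists of free maps. The map $\Pi$ is injective on it, because the tuple $(P_i)$ determines $v$. Its image $Y\subset\mathbb W$ is therefore a constructible set of dimension $k$.

Let $R$ be the union of the closure of $\overline Y\setminus Y$ and the subvariety of Lemma \ref{lem:dim}. Since $k\geqslant d-1$, we have $\dim R<k$.

For sufficiently divisible $\ell$, the polynomials of degree $\ell$ embed $\mathbb W$ in a projective space. The common zero set of $k$ general such polynomials misses $R$ and meets $\overline Y$ in a non-empty finite set. By Lemma \ref{lem:sections}, these polynomials define $k$ sections of $\LL^\ell$ which satisfy the hypotheses of Lemma \ref{lem:local}(ii).
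\end{proof}

\section{Integral tori in coadjoint orbits}\label{sec:tori}

We return to the flag variety $X$ of Section \ref{ss:alg}. Let $\lambda$ be an integral weight with $\lambda_i\geqslant\kappa_i$ for $i\in I$ and $\lambda_i=0$ otherwise. The bundle $\E=\E_\lambda$ is very ample. Fix $\Phi$, $\tau$ and $\Delta$ as in Theorem \ref{thm:string}. The torus we need will lie over an interior lattice point of $\Delta$.

\begin{Lem}\label{lem:interior}
The polytope $\Delta$ has dimension $n$ and contains a lattice point in its interior.
\end{Lem}

\begin{proof}
A finite-dimensional space of polynomials has as many highest exponents as its dimension. By Theorem \ref{thm:string}, the Ehrhart quasi-polynomial of $\Delta$ is therefore the Hilbert polynomial $m\mapsto\chi(\E^m)$. It has degree $n$, so $\dim\Delta=n$.

By Ehrhart--Macdonald reciprocity for rational polytopes \cite[Theorem 4.1]{BR}, the number of interior lattice points is the value of this polynomial at $-1$, multiplied by $(-1)^n$. By Serre duality it equals
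\[
(-1)^n\chi(\E^{-1})=\chi(K_X\otimes\E)=\chi(\E_{\lambda-\kappa}).
\]
This is positive because $\lambda-\kappa$ is dominant.
\end{proof}

\begin{Pro}\label{prop:tori}
If $\lambda$ is integral, $\lambda_i\geqslant\kappa_i$ for $i\in I$, and $\lambda_i=0$ for $i\notin I$, then $(\Orb_\lambda,\omega_\lambda)$ contains an integral Lagrangian torus.
\end{Pro}

\begin{proof}
Choose $m$ so that $m\Delta$ has integral vertices, and let $\Gamma=m\Delta\cap\Z^n$. Choose a basis of $H^0(X,\E^m)$ whose associated polynomials $f_\gamma$, $\gamma\in\Gamma$, have highest terms $t^\gamma$. Let $g$ be a non-zero polynomial such that $\Phi$ is an open embedding on $\{g\neq0\}$. There is a vector $b\in\Z^n$ such that, for $g$ and for each $f_\gamma$, the highest exponent is the unique exponent with the largest pairing with $b$.

For $s>0$, rescale the basis element indexed by $\gamma$ by the factor $e^{-s\langle b,\gamma\rangle}$. The rescaled basis defines a projective embedding of $X$. It induces a Hermitian metric on $\E$ whose Chern form $\omega_s$ is K\"ahler. By Moser's theorem, $(X,\omega_s)$ is symplectomorphic to $(\Orb_\lambda,\omega_\lambda)$. So it suffices to find an integral torus for one value of $s$.

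Put $\Phi_s(t)=\Phi(e^{sb_1}t_1,\dots,e^{sb_n}t_n)$. Normalize $d^c$ so that $d^c\log|t_j|^2=d\theta_j/2\pi$, where $\theta_j=\arg t_j$. Then $\Phi_s^*\omega_s=dd^c\varphi_s$, where
\[
\varphi_s=\frac1m\log\sum_{\gamma\in\Gamma}\big|e^{-s\langle b,\gamma\rangle}f_\gamma(e^{sb_1}t_1,\dots,e^{sb_n}t_n)\big|^2 .
\]
As $s\to\infty$, this converges smoothly on compact subsets of $(\C^\times)^n$ to
\[
\varphi_\infty=\frac1m\log\sum_{\gamma\in\Gamma}|t^\gamma|^2 .
\]
By the same limit applied to $g$, the map $\Phi_s$ is an embedding near any given compact subset of $(\C^\times)^n$ once $s$ is large.

Write $\varphi_\infty=F(y)$ with $y_j=\log|t_j|^2$. The function $F$ has positive definite Hessian, and $\nabla F$ is a diffeomorphism from $\R^n$ onto the interior of $\Delta$. Moreover,
\[
d^c\varphi_\infty=\sum_j\frac{\partial F}{\partial y_j}\,\frac{d\theta_j}{2\pi}.
\]
Let $\gamma_0$ be the lattice point of Lemma \ref{lem:interior}, and let $T=\{\nabla F=\gamma_0\}$. On this torus $d^c\varphi_\infty$ restricts to a closed form with integer periods.

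Consider the forms $\beta_r=(1-r)\,d^c\varphi_\infty+r\,d^c\varphi_s$ for $0\leqslant r\leqslant1$. For large $s$, the forms $d\beta_r$ are symplectic on a fixed neighborhood of $T$, and the vector field $V_r$ defined by $\iota_{V_r}d\beta_r=-\partial_r\beta_r$ is uniformly small there. Its flow $\rho_r$ is therefore defined on $T$ up to time $1$ and stays in this neighborhood. By Cartan's formula, $\rho_r^*\beta_r-\beta_0$ is exact on $T$. Hence $d^c\varphi_s$ restricts to a closed form with integer periods on $\rho_1(T)$, and
\[
L=\Phi_s(\rho_1(T))
\]
is an embedded Lagrangian torus in $(X,\omega_s)$.

In the unitary frame $\tau/|\tau|$, the Chern connection of $\E$ pulls back under $\Phi_s$ to the connection form $\pm2\pi\sqrt{-1}\,d^c\varphi_s$. Its holonomy along every loop in $L$ is therefore trivial. The holonomy around the boundary of a disc $D$ is $\exp(\pm2\pi\sqrt{-1}\int_D\omega_s)$. So every disc with boundary on $L$ has integer area.
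\end{proof}

\end{document}
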